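\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{hyp}[lem]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\zero}{\mathbf 0}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\restr}{\llcorner}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Energy quantisation and mean curvature flow for the interfaces of two-component Bose--Einstein condensates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two segregated Bose--Einstein condensates in the Thomas--Fermi regime, in any dimension and for any fixed ratio larger than one between the coupling strengths. The ground states are known to be described by a weighted perimeter. We prove that this model governs all non-negative stationary states of bounded renormalised energy, with no minimality or stability assumption. The interface energy converges to an integer multiple of the surface tension on a rectifiable set, and this set satisfies the Young--Laplace law. We also prove that the imaginary time evolution converges, past singularities, to an integral Brakke flow. The theorems of Hutchinson--Tonegawa and Ilmanen thus hold for a coupled system. The proof does not use Modica's inequality, and it applies to cooperative double-well systems with any number of components.
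\end{abstract}

\section{Introduction}

Let $n\ge2$, $\beta>0$, and let $V\in C^\infty(\R^n)$ tend to $+\infty$ at infinity. Let $\rho:=(\lambda^2-V)_+$ be the Thomas--Fermi profile, normalised by $\int\rho=1$, and let $\D:=\{\rho>0\}$. For $u=(u_1,u_2)$ we set $\G_\eps(u):=\int_{\R^n}g_\eps(u)\,dx$, where
\begin{equation}\label{G}
g_\eps(u):=\frac\eps2|\nabla u|^2+\frac1{4\eps}(|u|^2-\rho)^2+\frac1{2\eps}(V-\lambda^2)_+|u|^2+\frac\beta{2\eps}u_1^2u_2^2 .
\end{equation}
Under the mass constraints
\begin{equation}\label{mass}
\int_{\R^n}u_j^2\,dx=\alpha_j>0,\qquad \alpha_1+\alpha_2=1,
\end{equation}
$\G_\eps$ is, up to an additive constant, $\eps$ times the Gross--Pitaevskii energy of a mixture with intracomponent coupling $1/\eps^2$ and intercomponent coupling $(1+\beta)/\eps^2$. The stationary states of the mixture solve
\begin{equation}\label{stat}
-\eps^2\Delta u_j+\big(V+u_j^2+(1+\beta)u_{3-j}^2\big)u_j=\lambda_ju_j,\qquad j=1,2,
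\end{equation}
for some multipliers $\lambda_j$. The gradient flow of $\G_\eps$, or imaginary time evolution at fixed chemical potential, is
\begin{equation}\label{flow}
\eps^2\partial_tu_j-\eps^2\Delta u_j+\big(V+u_j^2+(1+\beta)u_{3-j}^2\big)u_j=\lambda^2u_j,\qquad j=1,2.
\end{equation}

Goldman and Royo-Letelier \cite{GRL} proved that the energy in excess of that of a single condensate $\Gamma$-converges to $\sigma\int_{\partial^*A}\rho^{3/2}d\HH$. Here $A\subset\D$ is the region occupied by the first component, and
\begin{equation}\label{sigma}
\sigma:=\min\Big\{\int_\R\tfrac12|U'|^2+W_\beta(U)\,dz\ :\ U(-\infty)=(0,1),\ U(+\infty)=(1,0)\Big\},
\end{equation}
with $W_\beta(u):=\frac14(|u|^2-1)^2+\frac\beta2u_1^2u_2^2$. This identifies the limit of the ground states. It gives no information on the other solutions of \eqref{stat}, whose interfaces could fold, oscillate or carry a different tension. Our first theorem shows that only folding can survive in the limit.

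\begin{theo}[Stationary states]\label{thmstat}
Assume that $\D$ is connected. Let $u_\eps$ be smooth solutions of \eqref{mass}--\eqref{stat} with non-negative components and $\sup_\eps\G_\eps(u_\eps)<\infty$. Then there are a set $A\subset\D$ of locally finite perimeter in $\D$, a countably $\HH$-rectifiable set $\Sigma\subset\D$, a function $\theta:\Sigma\to\{1,2,\dots\}$ and $\kappa\in\R$ such that, along a subsequence:
\begin{itemize}
\item[(i)] $u_\eps\to(\sqrt\rho\,\chi_A,\sqrt\rho\,\chi_{\D\setminus A})$ in $L^2(\R^n)$, and $(\lambda_1-\lambda_2)/(2\eps)\to\kappa$;
\item[(ii)] $\eps|\nabla u_\eps|^2dx\rightharpoonup\sigma\theta\rho^{3/2}\HH\restr\Sigma$ in $\D$, and $\partial^*A=\{\theta\text{ is odd}\}$ up to an $\HH$-null set;
\item[(iii)] for every $X\in C^1_c(\D;\R^n)$,
\begin{equation}\label{YL}
\sigma\int_\Sigma\theta\big(\rho^{3/2}\dv_\Sigma X+X\cdot\nabla\rho^{3/2}\big)\,d\HH=\kappa\int_A\dv(\rho X)\,dx .
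\end{equation}
\end{itemize}
\end{theo}

On a smooth piece of $\Sigma$ with $\theta=1$, \eqref{YL} is the Young--Laplace law $\sigma\dv(\rho^{3/2}\nu)=\kappa\rho$, where $\nu$ is the outer unit normal to $A$. The second theorem is the corresponding statement for the flow. The initial data need only have bounded energy, and the conclusion holds for all times.

\begin{theo}[Imaginary time evolution]\label{thmflow}
Let $u_\eps$ be smooth solutions of \eqref{flow} on $\R^n\times[0,\infty)$ with non-negative components, such that
\begin{equation}\label{diss}
\sup_{\eps,t}\Big(\G_\eps(u_\eps(t))+\int_0^t\!\!\int_{\R^n}\eps|\partial_tu_\eps|^2\Big)<\infty .
\end{equation}
Along a subsequence, $g_\eps(u_\eps(t))dx\rightharpoonup m_t$ in $\D$ for every $t\ge0$. For almost every $t$ we have $m_t=\sigma\theta_t\rho^{3/2}\HH\restr\Sigma_t$, where $(\Sigma_t,\theta_t)$ is an integral varifold with generalised mean curvature $H\in L^2_\loc(m_t)$. With $v:=H-\frac32(\nabla\log\rho)^\perp$, Brakke's inequality
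\begin{equation}\label{brakke}
\int\phi\,dm_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\phi|v|^2+\nabla\phi\cdot v+\partial_t\phi\big)\,dm_t\,dt
\end{equation}
holds for all $0\le t_1<t_2$ and all non-negative $\phi\in C^1_c(\D\times[0,\infty))$.
\end{theo}

Both results follow from Theorem \ref{thmgen}, a compactness theorem for cooperative systems with two wells. They concern non-negative states, so vortices and dark solitons are excluded, and they make no assertion on $\partial\D$.

\medskip

For the scalar Allen--Cahn equation, these statements are due to Hutchinson and Tonegawa \cite{HT}, Ilmanen \cite{Ilm} and Tonegawa \cite{Ton}. R\"oger and Sch\"atzle \cite{RS} treated square integrable forcing terms for $n\le3$. All these works rest on Modica's inequality \cite{Mod}, or on an approximate version of it, and on the resulting monotonicity formula. The inequality is false for general systems \cite{Smy}, and we do not know whether it holds for $W_\beta$.

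For systems much less is known. Bethuel \cite{Bet} proved that in the plane the energy of critical points concentrates on a rectifiable set, which carries a stationary varifold. His theorem gives neither equipartition nor quantisation of the energy. Convergence to mean curvature flow has been proved assuming convergence of the energies \cite{LS}, or as long as a classical solution exists \cite{FM}. We refer to the introduction of \cite{AFG} for further recent work on the monotonicity formula, including that of Laux and Takasao. Methods based on comparison alone, such as \cite{BS}, locate the interface but do not control its energy or its multiplicity.

For condensates, $\Gamma$-limits in other regimes are computed in \cite{ARL,GM}. The one-dimensional profile is studied in \cite{ABCP,AS}. Farina, Sciunzi and Soave \cite{FSS} proved its uniqueness, together with the one-dimensional symmetry of entire solutions having uniform limits. They also used the fact that for $\beta=2$ the homogeneous system splits into two Allen--Cahn equations. To our knowledge, outside this decoupled case, Theorems \ref{thmstat} and \ref{thmflow} are new even for $n=2$.

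\medskip

The scalar theory first proves equipartition and then identifies the profile. We proceed in the opposite order, in three steps.

First, a positive proportion of any interface with bounded density is close to the one-dimensional profile. This is shown by sliding spherical barriers and counting contact points. It is a discrete version, for systems, of a measure estimate of Savin \cite{Sav}.

Second, the density is bounded at most points. We obtain this by applying the heat flow to the energy and to its stress tensor, and by estimating an entropy. The underlying principle, that a divergence constraint limits concentration, is that of \cite{DPR}; see \cite{ASW} for a martingale model.

Third, a double counting argument, in the spirit of the mass transport principle \cite{BLPS}, improves ``a positive proportion'' to ``almost all''. Equipartition follows at once. Integrality then follows from Allard's strong constancy lemma \cite{All2}.

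\medskip

Section \ref{sec:not} collects notation and facts from geometric measure theory. In Section \ref{sec:coop} we rewrite the Gross--Pitaevskii system as a cooperative system and state Theorem \ref{thmgen}. Section \ref{sec:entire} deals with entire solutions, and Section \ref{sec:conv} contains the proof of Theorem \ref{thmgen}. We return to condensates in Section \ref{sec:bec}.

\section{Notation}\label{sec:not}

We write $|E|$ for the Lebesgue measure of a set $E$, $\chi_E$ for its characteristic function and $\partial^*E$ for its reduced boundary \cite{AFP}. The symbol $\rightharpoonup$ denotes convergence of Radon measures. For a map $u$, the matrix $\nabla u\otimes\nabla u$ has entries $\partial_iu\cdot\partial_ju$. The eigenvalues of a symmetric matrix are $\gamma_1\le\dots\le\gamma_n$. The function $\gamma_1+\gamma_2$ is concave and one-homogeneous, being the minimum of the traces on two-dimensional subspaces. Inequalities between vectors are understood componentwise. The letters $c,C$ denote positive constants which do not depend on $\eps$.

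\subsection{Varifolds}

An $(n-1)$-varifold $\mathbf V$ is a Radon measure on pairs $(x,P)$, where $P$ is a hyperplane. Its weight $\mu$ is its marginal in $x$, and its first variation is $\delta\mathbf V(X)=\int\dv_PX\,d\mathbf V$. It is rectifiable if $\mu=\vartheta\HH\restr\Sigma$ with $\Sigma$ countably rectifiable and $P=T_x\Sigma$ almost everywhere. It is integral if moreover $\vartheta$ is integer valued. The generalised mean curvature $H$ is defined by $\delta\mathbf V(X)=-\int H\cdot X\,d\mu$.

\begin{theo}[{Allard \cite[3.5 and 5.5]{All}}]\label{allard}
If $\delta\mathbf V$ is a Radon measure and $\limsup_{r\to0}r^{1-n}\mu(B_r(x))>0$ for $\mu$-almost every $x$, then $\mathbf V$ is rectifiable. At $\mu$-almost every $x$, its blow-ups converge as varifolds to the plane $T_x\Sigma$ with constant density $\vartheta(x)\in(0,\infty)$.
\end{theo}

\subsection{Strong constancy}

The next lemma goes back to \cite{All2}; see also \cite{DDG}.

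\begin{lem}\label{const}
Let $\vartheta_k$, $E_k$, $h_k$ be continuous scalar, matrix and vector fields on $\overline B_2\subset\R^d$, with $\nabla\vartheta_k=\dv E_k+h_k$. Assume that $E_k,h_k\to0$ in $L^1$ and that $\vartheta_k$ converges to a constant $\vartheta$ in distributions. Then $\vartheta_k\to\vartheta$ in measure on $B_1$.
\end{lem}

\begin{proof}
Extend $E_k$ and $h_k$ by zero, and let $w_k$ be the Newtonian potential solving $\Delta w_k=\dv\dv E_k+\dv h_k$. Then $w_k\to0$ in distributions. By the weak $(1,1)$ inequality of Calder\'on and Zygmund, $w_k\to0$ also in measure on $B_2$. The functions $\vartheta_k-w_k$ are harmonic in $B_2$ and converge to $\vartheta$ in distributions, hence uniformly on $B_1$.
\end{proof}

\section{From the Gross--Pitaevskii system to a cooperative system}\label{sec:coop}

Let $\eta_\eps$ minimise $\G_\eps(\cdot,0)$ under the constraint $\int\eta_\eps^2=1$. Under \eqref{mass}, the functional called $\eps\mathcal F_{\eps,\beta}$ in \cite{GRL} equals $\G_\eps(u)-\G_\eps(\eta_\eps,0)$. Testing with a multiple of $(\sqrt\rho-\sqrt\eps)_+$ gives $0\le\G_\eps(\eta_\eps,0)\le C$. The energy bound of Theorem \ref{thmstat} is therefore the same as the one in \cite{GRL}.

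We work with the following class of potentials. Let $m\ge2$, $Q:=[0,1]^m$, $\zero:=(0,\dots,0)$ and $\one:=(1,\dots,1)$.

\begin{hyp}\label{hypW}
The potential $W\in C^\infty(\R^m)$ satisfies:
\begin{itemize}
\item[(i)] $W>0$ on $Q\setminus\{\zero,\one\}$, and at the wells $\zero$ and $\one$ we have $W=0$, $\nabla W=0$ and $D^2W>0$;
\item[(ii)] $\partial_i\partial_jW<0$ in $(0,1)^m$ for $i\ne j$;
\item[(iii)] there is a solution of $U''=\nabla W(U)$ on $\R$ with $U(-\infty)=\zero$, $U(+\infty)=\one$ and $U_j'>0$ for all $j$.
\end{itemize}
\end{hyp}

The profile $U$ converges exponentially to the wells and satisfies $\frac12|U'|^2=W(U)$. We set $\sigma:=\int_\R|U'|^2$.

In the variables $(u_1,1-u_2)$, the potential $W_\beta$ satisfies Hypothesis \ref{hypW}.\begin{itemize}
\item Its Hessians at the wells have eigenvalues $2$ and $\beta$.
\item In the original variables, $\partial_1\partial_2W_\beta=2(1+\beta)u_1u_2$.
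\item Problem \eqref{sigma} has a non-negative minimiser \cite[Th.~2.1]{ABCP}, whose components are strictly monotone \cite[Th.~1.1]{FSS}.
\end{itemize}
In particular the two definitions of $\sigma$ agree. We leave this change of variables implicit from now on.

Given a positive weight $a_\eps$ and a map $u_\eps$, we define
\begin{equation}\label{eTf}
\begin{gathered}
e_\eps:=\frac\eps2|\nabla u_\eps|^2+\frac{a_\eps}\eps W(u_\eps),\qquad T_\eps:=e_\eps\,\Id-\eps\nabla u_\eps\otimes\nabla u_\eps,\\
f_\eps:=-\eps\Delta u_\eps+\frac{a_\eps}\eps\nabla W(u_\eps),
\end{gathered}
\end{equation}
and $\mu_\eps:=e_\eps\,dx$. A direct computation gives
\begin{equation}\label{divT}
(\dv T_\eps)_i=f_\eps\cdot\partial_iu_\eps+\eps^{-1}W(u_\eps)\,\partial_ia_\eps .
\end{equation}

\begin{hyp}\label{hypu}
The set $\Omega\subset\R^n$ is open, $a_\eps\to a>0$ in $C^1_\loc(\Omega)$, and $u_\eps\in C^2(\Omega;\R^m)$. On every compact subset of $\Omega$,
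\[
\sup\dist(u_\eps,Q)\to0,\qquad \eps|f_\eps|\le C,\qquad \int\Big(e_\eps+\frac{|f_\eps|^2}\eps\Big)dx\le C .
\]
\end{hyp}

\begin{theo}\label{thmgen}
Under Hypotheses \ref{hypW} and \ref{hypu},
\[
\frac\eps2|\nabla u_\eps|^2-\frac{a_\eps}\eps W(u_\eps)\to0\quad\text{in }L^1_\loc(\Omega).
\]
Along a subsequence, $u_\eps\to\chi_A\one$ in $L^1_\loc(\Omega)$ for a set $A$ of locally finite perimeter, and
\[
\mu_\eps\rightharpoonup\mu:=\sigma\theta\sqrt a\,\HH\restr\Sigma,\qquad T_\eps\,dx\rightharpoonup(\Id-\nu\otimes\nu)\,\mu .
\]
Here $\Sigma$ is countably rectifiable with unit normal $\nu$, the function $\theta$ takes positive integer values, and $\partial^*A=\{\theta\text{ is odd}\}$ up to an $\HH$-null set.
\end{theo}

To apply this theorem we divide by the square root of a background density. Let $a$ be smooth and positive, $u=\sqrt a\,w$ and $q:=\sqrt a\,\Delta\sqrt a$. Then
\begin{equation}\label{change}
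\sqrt a\Big(-\eps\Delta u_j+\frac1\eps\big(u_j^2+(1+\beta)u_{3-j}^2-a\big)u_j\Big)=F_j-\eps qw_j,
\end{equation}
where $F:=-\eps\dv(a\nabla w)+\eps^{-1}a^2\nabla W_\beta(w)$. Let $T_\eps$ be the tensor associated with $w$ and $a$. By \eqref{divT}, for every compactly supported vector field $X$,
\begin{equation}\label{inner}
\int aT_\eps:\nabla X+\Big(\frac\eps2|\nabla w|^2+\frac{2a}\eps W_\beta(w)\Big)X\cdot\nabla a\,dx=-\int F\cdot(X\cdot\nabla)w\,dx .
\end{equation}
If the conclusion of Theorem \ref{thmgen} holds for $w=w_\eps$ and $a=a_\eps\to\rho$, then the left-hand side of \eqref{inner} converges to the left-hand side of \eqref{YL}.

\section{The optimal profile and entire solutions}\label{sec:entire}

We begin with the corrector used to build barriers.

\begin{lem}\label{corr}
There are $\xi\in C_c^\infty((-1,1))$ and a smooth $\varphi:\R\to\R^m$, with $\varphi$ and $\varphi'$ bounded, such that
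\[
\mathcal L\varphi:=-\varphi''+D^2W(U)\varphi=(1-\xi)\one ,
\]
and such that $\varphi$ has limits at $\pm\infty$ whose components are all positive.
\end{lem}

\begin{proof}
The operator $\mathcal L$ is self-adjoint on $L^2(\R;\R^m)$, its essential spectrum is bounded away from zero, and $\mathcal LU'=0$. For a compactly supported $w$ with components $w_j=U_j'h_j$,
\[
\int\mathcal Lw\cdot w=\sum_j\int U_j'^2h_j'^2+\sum_{i<j}\int|\partial_i\partial_jW(U)|\,U_i'U_j'(h_i-h_j)^2 .
\]
By density and Fatou's lemma, the kernel of $\mathcal L$ is spanned by $U'$.

The Hessians at the wells are positive definite and have non-positive off-diagonal entries. Their inverses thus have non-negative entries, and the vectors $\varphi_-:=D^2W(\zero)^{-1}\one$ and $\varphi_+:=D^2W(\one)^{-1}\one$ have positive components.

Let $\varphi_0$ be smooth and equal to $\varphi_\pm$ near $\pm\infty$, and choose $\xi$ with $\int(1-\xi)\,\one\cdot U'=0$. The function $(1-\xi)\one-\mathcal L\varphi_0$ decays exponentially and is orthogonal to $U'$. It is therefore equal to $\mathcal L\varphi_1$ for some $\varphi_1\in H^2$. We take $\varphi:=\varphi_0+\varphi_1$.
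\end{proof}

Fix $\delta_0>0$ so small that $U([-2,2])$ is at distance more than $4\delta_0$ from the wells, and that
\begin{equation}\label{convex}
(w-\mathbf w)\cdot\nabla W(w)\ge c|w-\mathbf w|^2\qquad\text{if }\mathbf w\in\{\zero,\one\}\text{ and }|w-\mathbf w|\le2\delta_0 .
\end{equation}
Any smaller value of $\delta_0$ is admissible too. In the rest of this section, $a>0$ is a constant and $u:\R^n\to Q$ solves $\Delta u=a\nabla W(u)$. Its interface is
\[
K(u):=\{\dist(u,\{\zero,\one\})\ge\delta_0\}.
\]
For $L\ge1$, a point $x$ is \emph{$L$-flat} if there are a unit vector $\nu$ and $b\in\R$ such that
\begin{equation}\label{flat}
\big\|u(x+y)-U(\sqrt a\,\nu\cdot y+b)\big\|_{C^1(\{|y|\le L\})}<1/L .
\end{equation}
We denote by $\mathcal P_L(u)$ the set of $L$-flat points at which $\dist(u,\{\zero,\one\})>\delta_0$.

\begin{prop}\label{slide}
Let $a=1$. There is $c>0$, and for every $L$ there is $r_0(L)$, with the following property. If $r:=\dist(x_0,K(u))$ is finite and $r\ge r_0(L)$, then
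\[
|\mathcal P_L(u)\cap B_{4r}(x_0)|\ge c\,r^{n-1}.
\]
\end{prop}

\begin{proof}
In $B_r(x_0)$ the solution stays within $\delta_0$ of a single well. Our hypotheses are invariant under $u\mapsto\one-u$, so we may assume that this well is $\zero$. By \eqref{convex} we have $\Delta|u|^2\ge c|u|^2$ in this ball, so that $|u|\le Ce^{-cr}$ in $B_{3r/4}(x_0)$. Throughout the proof $r$ is large.

\emph{Step 1: the barriers.} Let $\tau:=C_0/r$, with $C_0$ to be chosen, and let $\Psi:=U+\tau\varphi$. By Lemma \ref{corr},
\[
\Psi\ge c\tau\one\ \text{ on }\R,\qquad \Psi\ge(1+c\tau)\one\ \text{ on }[r/4,\infty),\qquad |\Psi|\le C\tau\ \text{ on }(-\infty,-r/2].
\]
For $y\in B_{r/4}(x_0)$ and $s\ge r/4$, set $z:=|x-y|-s$ and $\Psi_{y,s}(x):=\Psi(z)$. Where $|x-y|\ge r/4$,
\begin{equation}\label{barrier}
\Delta\Psi_{y,s}=\nabla W(\Psi_{y,s})-\tau(1-\xi(z))\one+O(\tau^2+1/r),
\end{equation}
with a constant independent of $C_0$.

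\emph{Step 2: the contact points.} For every $s$, all the components of $\Psi_{y,s}-u$ are positive where $|x-y|\le r/2$ and where $z\ge r/4$. For $s=r/4$ they are thus positive everywhere. For $s=2r$ this fails at the points of $K(u)\cap\partial B_r(x_0)$. Hence there is a first $s\in(r/4,2r)$ for which $w:=\Psi_{y,s}-u\ge0$ has a component $w_j$ vanishing at some point $x$, and $|x-y|\ge r/2$. We call $x$ a contact point of $y$.

At $x$, we go from $u$ to $\min(\Psi_{y,s},\one)$ inside $Q$, and then to $\Psi_{y,s}$, by increasing the components other than the $j$-th. Along the first segment $\partial_jW$ does not increase, by Hypothesis \ref{hypW}(ii). The second segment has length $O(\tau)$, and the mixed derivatives of $W$ are at most $C\tau$ on it. Therefore $\partial_jW(\Psi_{y,s})-\partial_jW(u)\le C\tau^2$, and \eqref{barrier} gives
\[
0\le\Delta w_j(x)\le-\tau(1-\xi(z))+C_1(\tau^2+1/r).
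\]
With $C_0:=4C_1$ this forces $\xi(z)\ne0$. So $|z|<1$ at every contact point.

\emph{Step 3: the solution near a contact point.} Fix $\varrho\ge1$. For $r$ large in terms of $\varrho$, the values of $\Psi_{y,s}$ on $B_{4\varrho}(x)$ lie in a compact subset of $(0,1)^m$ depending only on $\varrho$. On this ball, the off-diagonal entries of $\int_0^1D^2W(u+tw)\,dt$ are then at most $-c_\varrho$. By \eqref{barrier},
\[
|\Delta w|\le C|w|+C\tau,\qquad \Delta w_j\le Cw_j-c_\varrho\sum_{i\ne j}w_i+C\tau .
\]
Let $M(t)\ge0$ and $N(t)\ge0$ be the means of $w_j$ and of $\sum_{i\ne j}w_i$ on $\partial B_t(x)$. Since $M(0)=0$,
\[
0\le M(t)\le\int_0^tt_1^{1-n}\int_0^{t_1}t_2^{n-1}\big(CM(t_2)-c_\varrho N(t_2)+C\tau\big)\,dt_2\,dt_1 .
\]
Dropping $N$, Gronwall's lemma gives $M\le C_\varrho\tau$ on $[0,4\varrho]$. The same inequality at $t=4\varrho$ then bounds $\int_0^{2\varrho}t^{n-1}N\,dt$ by $C_\varrho\tau$. Thus $\|w\|_{L^1(B_{2\varrho}(x))}\le C_\varrho\tau$, and interior elliptic estimates yield
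\begin{equation}\label{close}
\big\|u-U(|\cdot-y|-s)\big\|_{C^1(\overline B_\varrho(x))}\le C_\varrho/r .
\end{equation}
On this ball the sphere can be replaced by its tangent plane, with a further error $C_\varrho/r$. Taking $\varrho=L+1$, we find that $B_1(x)\subset\mathcal P_L(u)$ if $r\ge r_0(L)$.

\emph{Step 4: counting.} Let $x$ and $\tilde x$ be contact points of $y$ and $\tilde y$, with $|x-\tilde x|\le2$. We apply \eqref{close} with $\varrho=2$ to both and evaluate the gradient of the first component of $u$ at $\tilde x$. Since $U_1'\ge c$ on $[-3,3]$,
\[
\Big|\frac{\tilde x-y}{|\tilde x-y|}-\frac{\tilde x-\tilde y}{|\tilde x-\tilde y|}\Big|\le\frac Cr .
\]
So $\tilde y$ is at distance at most $C$ from the line through $x$ and $y$, where $C$ does not depend on $L$.

Take a maximal $2$-separated family of contact points, and let $k$ be its cardinality. We have just seen that $B_{r/4}(x_0)$ is covered by $k$ tubes of radius $C$. Hence $k\ge cr^{n-1}$. The unit balls centred at these points are disjoint and contained in $\mathcal P_L(u)\cap B_{4r}(x_0)$.
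\end{proof}

\begin{prop}\label{proportion}
Let $a$ range in a compact subset of $(0,\infty)$. There is $c_1>0$, and for all $L,M$ there is $R_0(L,M)\ge1$, with the following property. If $R\ge R_0(L,M)$, $0\in K(u)$ and $\int_{B_{2R}}aW(u)\le MR^{n-1}$, then
\[
|\mathcal P_L(u)\cap B_{5R}|\ge c_1R^{n-1}.
\]
\end{prop}

\begin{proof}
After a dilation we may assume that $a=1$. For $x\in B_R$, let $r(x):=\dist(x,K(u))<R$, and let $r_0=r_0(L)\ge1$.

Since $\nabla u$ is bounded, $W(u)\ge c$ on a ball of radius $c\le1$ around each point of $K(u)$. So $\int_{B_{r_0+1}(x)}W(u)\ge c$ whenever $r(x)\le r_0$. By Fubini's theorem these points $x$ fill a volume at most $Cr_0^nMR^{n-1}$, which is less than $|B_R|/2$ for large $R$.

We apply Vitali's covering lemma to the balls $B_{4r(x)}(x)\subset B_{5R}$ centred at the remaining points. This gives disjoint balls $B_{4r_i}(x_i)$ with $\sum r_i^n\ge cR^n$. Since $r_i\le R$, we have $\sum r_i^{n-1}\ge cR^{n-1}$. We conclude by Proposition \ref{slide}.
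\end{proof}

\section{Convergence of the energy measures}\label{sec:conv}

In this section Hypotheses \ref{hypW} and \ref{hypu} are in force. Estimates are made on compact subsets $\Omega'$ of $\Omega$, for small $\eps$, and the constants may depend on $\Omega'$. We set
\[
K_\eps:=\{\dist(u_\eps,\{\zero,\one\})\ge\delta_0\}.
\]
Since $\eps^2|\Delta u_\eps|\le C$, the maps $u_\eps(x+\eps\,\cdot)$ are locally bounded in $C^{1,1/2}$. In particular $e_\eps\le C/\eps$, and $W(u_\eps)\ge c$ on a ball of radius $c\eps$ around each point of $K_\eps$. The energy bound and Fubini's theorem then give
\begin{equation}\label{vol}
|\{x\in\Omega':\dist(x,K_\eps)\le R\eps\}|\le C_R\,\eps .
\end{equation}

\subsection{Compactness and density bounds}

Let $\Upsilon:\R^m\to[0,1]$ be smooth, equal to $0$ on $B_{\delta_0}(\zero)$ and to $1$ on $B_{\delta_0}(\one)$. Then
\begin{equation}\label{MM}
|\nabla\Upsilon(u_\eps)|\le C\sqrt{W(u_\eps)}\,|\nabla u_\eps|\le Ce_\eps .
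\end{equation}
We pass to a subsequence such that $\mu_\eps\rightharpoonup\mu$ and, by compactness in $BV$,
\begin{equation}\label{BV}
u_\eps\to\chi_A\one\ \text{ in }L^1_\loc(\Omega),\qquad |D\chi_A|\le C\mu\ \text{ locally}.
\end{equation}
This step does not use the bounds on $f_\eps$.

\begin{lem}\label{cacc}
For every Lipschitz function $\phi$ supported in $\Omega'$,
\begin{equation}\label{caccio}
\int\phi^2e_\eps\le C\int\Big(\frac{\phi^2}\eps\chi_{K_\eps}+\eps\phi^2|f_\eps|^2+\eps|\nabla\phi|^2W(u_\eps)\Big).
\end{equation}
Moreover, for $R\ge1$,
\begin{equation}\label{tail}
\mu_\eps(\{x\in\Omega':\dist(x,K_\eps)\ge R\eps\})\le C(R^{-2}+\eps^2).
\end{equation}
\end{lem}

\begin{proof}
Let $\Gamma$ be a smooth vector field on $\R^m$, supported within $2\delta_0$ of the wells, with $\Gamma(w)=w-\mathbf w$ within $\delta_0$ of each well $\mathbf w$. Then $|\Gamma(u_\eps)|^2\le CW(u_\eps)$. Multiplying the definition of $f_\eps$ by $\phi^2\Gamma(u_\eps)$ and integrating, we get
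\begin{multline*}
\int\phi^2\Big(\eps\nabla\Gamma(u_\eps):\nabla u_\eps+\frac{a_\eps}\eps\nabla W(u_\eps)\cdot\Gamma(u_\eps)\Big)\\
=\int\big(\phi^2f_\eps-2\eps\phi(\nabla\phi\cdot\nabla)u_\eps\big)\cdot\Gamma(u_\eps).
\end{multline*}
By \eqref{convex}, the bracket on the left is at least $ce_\eps-C\eps^{-1}\chi_{K_\eps}$. Young's inequality gives \eqref{caccio}. For \eqref{tail}, take for $\phi$ the product of a fixed cut-off function with $\min(1,\dist(\cdot,K_\eps)/(R\eps))$.
\end{proof}

The next lemma takes the place of the monotonicity formula. Let $G_t$ be the heat kernel on $\R^n$.

\begin{lem}\label{entropy}
Let $p_0>0$ be a smooth, exponentially decaying function on $\R^n$, and let $S_0$ be a smooth field of symmetric matrices. Assume that each derivative of $p_0$ and $S_0$ is bounded by a multiple of $p_0$, and that
\begin{equation}\label{struct}
\int\Big(p_0+\frac{|\dv S_0|^2}{p_0}\Big)\le C_0,\qquad |S_0|\le C_0p_0,\qquad(\gamma_1+\gamma_2)(S_0)\ge c_0p_0 .
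\end{equation}
Let $p_t:=G_t*p_0$, let $\psi\in C^2(\R)$ satisfy $0\le\psi'\le1$ and $|\psi''|\le1$, and set
\[
\Phi_\psi(t):=\int_{\R^n}p_t\,\psi\big(\log(\sqrt t\,p_t)\big)\,dx .
\]
Then $\Phi_\psi(s)\le\Phi_\psi(t)+C$ for $0<s\le t\le1$, where $C$ depends only on $n$, $c_0$ and $C_0$.
\end{lem}

\begin{proof}
We write $p=p_t$, $S=G_t*S_0$, $B=S/p$ and $\ell=\log(\sqrt t\,p)$. The qualitative assumptions are preserved by the heat flow, and they justify the integrations by parts below. By convexity, \eqref{struct} is preserved as well. In particular $|B|\le C_0$ and $\gamma_2(B)\ge c_0/2$.

\emph{Step 1: the error term.} The heat equation gives $\frac d{dt}\int p|B|^2=-2\int p|\nabla B|^2$. Hence $D:=|\nabla B|+|\dv S|/p$ satisfies
\begin{equation}\label{Dint}
\int_0^1\!\!\int pD^2\,dx\,dt\le C .
\end{equation}
Since $\dv S=p(B\nabla\ell+\dv B)$, we also have $|B\nabla\ell|\le CD$.

\emph{Step 2: the degenerate direction.} Let $\eta:\R\to[0,1]$ be smooth, equal to $1$ on $[-c_0/8,c_0/8]$ and supported in $[-c_0/4,c_0/4]$. Set $Y:=\eta(\gamma_1(B))\,\nu$, where $\nu$ is a unit eigenvector of $B$ for $\gamma_1(B)$. On the support of $Y$ we have $\gamma_2-\gamma_1\ge c_0/4$. So $Y$ is locally smooth up to its sign, and $|\nabla Y|\le CD$. All the expressions below are even in $Y$, and are thus globally defined.

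By Step 1, the components of $\nabla\ell$ orthogonal to $\nu$ are bounded by $CD$. The same holds for $\nu\cdot\nabla\ell$ wherever $|\gamma_1|\ge c_0/8$. Moreover
\[
(Y\cdot\nabla)Y=\eta^2(\nu\cdot\nabla)\nu+\eta\eta'(\nu\cdot\nabla\gamma_1)\,\nu .
\]
The first term is orthogonal to $\nu$, and the second vanishes where $|\gamma_1|\le c_0/8$. Consequently
\begin{equation}\label{tang}
0\le|\nabla\ell|^2-(Y\cdot\nabla\ell)^2\le CD^2,\qquad|(Y\cdot\nabla)Y\cdot\nabla\ell|\le CD^2 .
\end{equation}

\emph{Step 3: the differential inequality.} With $\psi'$ and $\psi''$ evaluated at $\ell$,
\begin{equation}\label{Phiprime}
\Phi_\psi'(t)=\int p\Big(\frac{\psi'}{2t}-(\psi'+\psi'')|\nabla\ell|^2\Big).
\end{equation}
The function $e^{|x|^2/4t}p$ is the Laplace transform of a positive measure, so it is log-convex. This gives the matrix Harnack inequality $D^2\ell\ge-\Id/(2t)$, see \cite{Ham}. We contract it with $p\psi'\,Y\otimes Y$ and integrate by parts. As $|Y|\le1$,
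\begin{equation}\label{ibp}
\int p(\psi'+\psi'')(Y\cdot\nabla\ell)^2\le\int\frac{p\psi'}{2t}-\int p\psi'\dv(Y\otimes Y)\cdot\nabla\ell .
\end{equation}
Now $\dv(Y\otimes Y)=Z+2(Y\cdot\nabla)Y$, where $Z:=(\dv Y)Y-(Y\cdot\nabla)Y$. The second term is controlled by \eqref{tang}. For the first, the second derivatives of $Y$ cancel in
\[
\dv Z=(\dv Y)^2-\sum_{i,j}\partial_iY_j\,\partial_jY_i=O(D^2).
\]
Furthermore $p\psi'\nabla\ell=\nabla\Theta$, where $\Theta:=\int_0^p\psi'(\log(\sqrt t\,q))\,dq$ lies in $[0,p]$. Thus
\[
\Big|\int p\psi'Z\cdot\nabla\ell\Big|=\Big|\int\Theta\dv Z\Big|\le C\int pD^2 .
\]
Combining this with \eqref{tang}, \eqref{Phiprime} and \eqref{ibp}, we obtain $\Phi_\psi'\ge-C\int pD^2$. The lemma follows from \eqref{Dint}.
\end{proof}

\begin{prop}\label{density}
(i) There is $r_1>0$ such that, for $\eps\le r\le r_1$ and $M\ge2$,
\[
\mu_\eps(\{x\in\Omega':\mu_\eps(B_r(x))\ge Mr^{n-1}\})\le C/\log M .
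\]
(ii) For $\mu$-almost every $x$, $\limsup_{r\to0}r^{1-n}\mu(B_r(x))>0$.
\end{prop}

\begin{proof}
Let $\zeta\in C_c^\infty(\Omega;[0,1])$ be equal to $1$ near $\Omega'$. Let $J_\eps$ be the probability density proportional to $\exp(-\sqrt{1+|x/\eps|^2})$, so that $|\nabla J_\eps|\le J_\eps/\eps$. Set
\begin{gather*}
d_\eps:=\eps\zeta^2|f_\eps|^2+\eps|\nabla\zeta|^2W(u_\eps),\\
p_0:=J_\eps*(\zeta^2e_\eps+d_\eps),\qquad S_0:=J_\eps*(\zeta^2T_\eps+d_\eps\Id).
\end{gather*}
Note that $\int d_\eps\le C\eps^2$. We may assume that $p_0$ is not identically zero. The qualitative assumptions of Lemma \ref{entropy} are then satisfied. Let us check \eqref{struct}, with constants independent of $\eps$.

Clearly $|S_0|\le Cp_0$ and $\int p_0\le C$. Next, $(\gamma_1+\gamma_2)(T_\eps)\ge2e_\eps-\eps|\nabla u_\eps|^2=2a_\eps W(u_\eps)/\eps$. By concavity, and by \eqref{caccio} with $\phi=\zeta\sqrt{J_\eps(x-\cdot)}$,
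\[
(\gamma_1+\gamma_2)(S_0)\ge2J_\eps*\big(\zeta^2a_\eps W(u_\eps)/\eps+d_\eps\big)\ge cp_0 .
\]
Finally, \eqref{divT} gives
\[
|\dv(\zeta^2T_\eps)|^2\le C\zeta^2e_\eps\big(\zeta^2|f_\eps|^2/\eps+(\zeta^2+|\nabla\zeta|^2)e_\eps\big),
\]
and we have $|\nabla J_\eps*d_\eps|^2\le\eps^{-2}p_0\,(J_\eps*d_\eps)$. The Cauchy--Schwarz inequality yields $\int|\dv S_0|^2/p_0\le C$.

With $k_t:=G_t*J_\eps$ and $\ell_t:=\log(\sqrt t\,p_t)$, we can write
\begin{equation}\label{rep}
\Phi_\psi(t)=\int(\zeta^2e_\eps+d_\eps)\,\big(k_t*\psi(\ell_t)\big)\,dx .
\end{equation}

(i) Take $\psi(\ell)=\log(1+e^\ell)$. Since $p_1\le C$, Lemma \ref{entropy} gives
\begin{equation}\label{upper}
\int p_t\log(1+\sqrt t\,p_t)\le C\qquad\text{for }0<t\le1 .
\end{equation}
For $t=r^2\ge\eps^2$ we have $k_t\ge cr^{-n}$ on $B_{2r}$. If $x\in\Omega'$ and $\mu_\eps(B_r(x))\ge Mr^{n-1}$, then $rp_t\ge cM$ on $B_r(x)$, and therefore $(k_t*\psi(\ell_t))(x)\ge c\log(1+cM)$. We conclude by \eqref{rep} and \eqref{upper}.

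(ii) Take $\psi(\ell)=N\arctan(\ell/N)$ with $N\ge1$, and fix $R\ge1$. Suppose that
\[
\zeta(x)\ge1/R,\qquad\dist(x,K_\eps)\le R\eps,\qquad|x'-x|\le R\eps .
\]
Then $\eps p_{\eps^2}(x')\ge c_R$ for small $\eps$, so $\psi(\ell_{\eps^2}(x'))\ge-C_R$. In the double integral \eqref{rep} with $t=\eps^2$, the other pairs $(x,x')$ carry a mass at most $C(R^{-2}+\eps^2)$, by \eqref{tail} and the decay of $k_t$. Since $\psi\ge-\pi N/2$, Lemma \ref{entropy} gives
\[
\Phi_\psi(t)\ge-C_R-CN(R^{-2}+\eps^2)\qquad\text{for }\eps^2\le t\le1 .
\]
As $\eps\to0$ with $t$ fixed, $p_t$ converges to $\bar p_t:=G_t*(\zeta^2\mu)$, locally uniformly and in $L^1$. With $\bar\ell_t:=\log(\sqrt t\,\bar p_t)$, we obtain
\[
\iint\psi\big(\bar\ell_t(x+\sqrt t\,y)\big)\,G_1(y)\,dy\,\zeta^2(x)\,d\mu(x)\ge-C_R-CNR^{-2}.
\]
By \eqref{upper}, the positive part of the integrand contributes at most $C$. Let $E$ be the set of points $x$ at which $r^{1-n}\mu(B_r(x))\to0$. For $x\in E$ and every $y$, we have $\bar\ell_t(x+\sqrt t\,y)\to-\infty$ as $t\to0$. Hence
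\[
\frac{\pi N}2\int_E\zeta^2d\mu\le C+C_R+CNR^{-2}.
\]
We divide by $N$, let $N\to\infty$, and then let $R\to\infty$. This shows that $\mu(E\cap\Omega')=0$.
\end{proof}

\subsection{Equipartition of the energy}

We say that $x\in\Omega$ is $L$-flat if \eqref{flat} holds with $u_\eps(x+\eps y)$ in place of $u(x+y)$ and $a_\eps(x)$ in place of $a$. This condition becomes stronger as $L$ increases. Since the weights $a_\eps$ are locally uniformly Lipschitz, for fixed $L,R$ and small $\eps$ we have
\begin{equation}\label{shift}
x'\text{ is $(2L+R)$-flat and }|x-x'|\le R\eps\quad\Longrightarrow\quad x\text{ is $L$-flat}.
\end{equation}

\begin{prop}\label{aeflat}
For every $L$, the set $\mathcal B$ of points of $K_\eps\cap\Omega'$ which are not $L$-flat has measure $o(\eps)$.
\end{prop}

\begin{proof}
\emph{Step 1: back to entire solutions.} Let $\delta:=\eps^{1/(n+1)}$. We call $x\in\Omega'$ exceptional if $\int_{B_{1/\delta}}|\eps f_\eps(x+\eps y)|^2dy>\delta$. By Fubini's theorem, the exceptional points have measure $O(\eps^3\delta^{-n-1})=O(\eps^2)$.

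Fix $L'$ and $M$, and let $R:=R_0(L',M)$ be given by Proposition \ref{proportion}. We claim that, for small $\eps$, every non-exceptional $x\in K_\eps\cap\Omega'$ with
\begin{equation}\label{densM}
\mu_\eps(B_{10R\eps}(x))\le M(R\eps)^{n-1}
\end{equation}
satisfies
\begin{equation}\label{many}
|\{x'\in K_\eps\cap B_{5R\eps}(x):x'\text{ is $L'$-flat}\}|\ge\tfrac12c_1R^{n-1}\eps^n .
\end{equation}
Otherwise, take a sequence of counterexamples $x_\eps$. Along a subsequence, the maps $u_\eps(x_\eps+\eps\,\cdot)$ converge in $C^1_\loc(\R^n)$ to an entire solution $u$ with values in $Q$, to which Proposition \ref{proportion} applies. If $y\in\mathcal P_{L'}(u)$, then $x_\eps+\eps y$ is an $L'$-flat point of $K_\eps$ for small $\eps$, because $\mathcal P_{L'}(u)$ is defined by strict inequalities. Fatou's lemma gives a contradiction.

\emph{Step 2: double counting.} Fix a large $M$ and an integer $N$. Define
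\[
L_1:=L,\qquad R_k:=R_0(L_k,M),\qquad L_{k+1}:=L_k+2L+5R_k .
\]
Let $\Omega''\subset\Omega$ be a compact neighbourhood of $\Omega'$. Let $\mathcal A_k$ be the set of points of $K_\eps\cap\Omega''$ which are $L_k$-flat but not $L_{k+1}$-flat. These sets are disjoint, so $\sum_k|\mathcal A_k|\le C\eps$ by \eqref{vol}.

Let $\mathcal B_k$ be the set of non-exceptional points of $\mathcal B$ which satisfy \eqref{densM} with $R=R_k$. Since $e_\eps\ge c/\eps$ on $K_\eps$, Proposition \ref{density}(i) gives, for $k\le N$ and small $\eps$,
\begin{equation}\label{rest}
|\mathcal B\setminus\mathcal B_k|\le C\eps/\log M+C\eps^2 .
\end{equation}
The constant does not depend on $k$.

We now measure in two ways the set of pairs $(x,x')\in\mathcal B_k\times\mathcal A_k$ with $|x-x'|<5R_k\eps$.
\begin{itemize}
\item Let $x\in\mathcal B_k$. By \eqref{shift}, no point of $B_{5R_k\eps}(x)$ is $L_{k+1}$-flat. By \eqref{many}, the corresponding points $x'$ thus have measure at least $\frac12c_1R_k^{n-1}\eps^n$.
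\item Let $x'\in\mathcal A_k$. If there is a corresponding point $x_0$, then all the others lie in $K_\eps\cap B_{10R_k\eps}(x_0)$. By \eqref{densM} they have measure at most $CMR_k^{n-1}\eps^n$.
\end{itemize}
It follows that $|\mathcal B_k|\le CM|\mathcal A_k|$. Adding \eqref{rest} and averaging over $k\le N$, we find
\[
\limsup_{\eps\to0}\frac{|\mathcal B|}\eps\le\frac C{\log M}+\frac{CM}N .
\]
It remains to let $N\to\infty$ and then $M\to\infty$.
\end{proof}

Let $\nu_\eps(x)$ be a measurable choice of unit eigenvector for the largest eigenvalue of $\nabla u_\eps\otimes\nabla u_\eps$.

\begin{cor}\label{equi}
For all $R$ and $L$,
\begin{equation}\label{nbflat}
\mu_\eps(\{x\in\Omega':\dist(x,K_\eps)\le R\eps,\ x\text{ is not $L$-flat}\})\to0 .
\end{equation}
Moreover $\eps\nabla u_\eps\otimes\nabla u_\eps-e_\eps\,\nu_\eps\otimes\nu_\eps\to0$ in $L^1_\loc(\Omega)$.
\end{cor}

\begin{proof}
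Let $x$ belong to the set in \eqref{nbflat}. Then $B_{(R+1)\eps}(x)$ contains a ball of radius $c\eps$ on which $u_\eps$ is at distance at least $\delta_0/2$ from the wells. By \eqref{shift}, no point of this ball is $(2L+R+1)$-flat. Proposition \ref{aeflat}, applied with $\delta_0/2$ in place of $\delta_0$, and Fubini's theorem show that such points $x$ have measure $o(\eps)$. Since $e_\eps\le C/\eps$, \eqref{nbflat} follows.

At an $L$-flat point, the identity $\frac12|U'|^2=W(U)$ gives
\[
|\eps\nabla u_\eps\otimes\nabla u_\eps-e_\eps\,\nu\otimes\nu|\le C/(L\eps),
\]
where $\nu$ is the vector in \eqref{flat}. Among unit vectors $\nu$, the Frobenius norm on the left is smallest for $\nu=\nu_\eps$. It is also bounded by $Ce_\eps$ everywhere. By \eqref{vol}, \eqref{tail} and \eqref{nbflat}, its integral over $\Omega'$ for $\nu=\nu_\eps$ is at most $C_R/L+C/R^2+o(1)$. We let $L\to\infty$ and then $R\to\infty$.
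\end{proof}

\subsection{Rectifiability and integrality}

\begin{proof}[Proof of Theorem \ref{thmgen}]
Taking the trace in Corollary \ref{equi} proves the first assertion.

\emph{Step 1: rectifiability.} Let $\mathbf V_\eps$ be the varifold with weight $\mu_\eps$ and plane $\nu_\eps(x)^\perp$ at $x$. Along a subsequence, $\mathbf V_\eps\rightharpoonup\mathbf V$ and $\eps^{-1}|f_\eps|^2dx\rightharpoonup\omega$. By Corollary \ref{equi},
\[
\delta\mathbf V(X)=\lim_{\eps\to0}\int T_\eps:\nabla X\,dx .
\]
By \eqref{divT}, $\dv T_\eps$ is bounded in $L^1_\loc$, so $\delta\mathbf V$ is a Radon measure. Proposition \ref{density}(ii) and Theorem \ref{allard} show that $\mathbf V$ is rectifiable. Thus $\mu=\vartheta\HH\restr\Sigma$ and $T_\eps\,dx\rightharpoonup(\Id-\nu\otimes\nu)\mu$. By \eqref{BV}, $\HH(\partial^*A\setminus\Sigma)=0$.

\emph{Step 2: blow-up.} Almost every point $x_0\in\Sigma$ has the following three properties.
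\begin{itemize}
\item The blow-up of $\mathbf V$ is a plane, say $\{x_n=0\}$, with density $\vartheta_0=\vartheta(x_0)$.
\item $\omega(B_r(x_0))=O(r^{n-1})$ as $r\to0$.
\item The blow-up $A_0$ of $A$ is a half-space if $x_0\in\partial^*A$, and is $\emptyset$ or $\R^n$ otherwise (see \cite[Th.~3.59 and 3.61]{AFP}).
\end{itemize}
In the case of a half-space, \eqref{BV} shows that its boundary is $\{x_n=0\}$.

The rescaled map $u_\eps(x_0+r\,\cdot)$ corresponds to the parameter $\eps/r$, the weight $a_\eps(x_0+r\,\cdot)$ and the forcing $rf_\eps(x_0+r\,\cdot)$. Under this rescaling $\int|f_\eps|^2/\eps$ is multiplied by $r^{3-n}$. A diagonal argument gives a new sequence, still denoted by $u_\eps$, which satisfies Hypothesis \ref{hypu} in $B_4$ and for which:
\begin{itemize}
\item $a_\eps\to a_0:=a(x_0)$ in $C^1$ and $\int|f_\eps|^2/\eps\to0$;
\item $u_\eps\to\chi_{A_0}\one$ in $L^1$;
\item $\mathbf V_\eps$ converges to the plane $\{x_n=0\}$ with density $\vartheta_0$.
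\end{itemize}
Let $\mathbf n$ be the last basis vector. By \eqref{divT} and Corollary \ref{equi}, in $L^1_\loc(B_4)$,
\begin{equation}\label{blow}
\dv T_\eps\to0,\qquad e_\eps\big(1-(\nu_\eps\cdot\mathbf n)^2\big)\to0,\qquad T_\eps-e_\eps(\Id-\mathbf n\otimes\mathbf n)\to0 .
\end{equation}

\emph{Step 3: the energy on vertical lines.} Let $\phi\in C_c^\infty((-1,1);[0,1])$ be equal to $1$ on $[-\frac12,\frac12]$. For $x'\in\R^{n-1}$ with $|x'|\le2$, set $\vartheta_\eps(x'):=\int\phi(x_n)e_\eps(x',x_n)\,dx_n$. For $i<n$,
\[
\partial_i\vartheta_\eps=\sum_{j<n}\partial_j\int\phi\,\big(e_\eps\delta_{ij}-(T_\eps)_{ij}\big)dx_n+\int\big(\phi\,(\dv T_\eps)_i+\phi'\,(T_\eps)_{in}\big)dx_n .
\]
By \eqref{blow} and Lemma \ref{const}, $\vartheta_\eps\to\vartheta_0$ in measure on $\{|x'|<1\}$.

\emph{Step 4: counting the layers.} Fix a large $R$, and then $\delta>0$ small in terms of $R$. A \emph{layer} above $x'$ is an interval $[t-2R\eps,t+2R\eps]$, with $|t|\le\frac14$, such that:
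\begin{itemize}
\item the first component of $u_\eps(x',t)$ equals $U_1(0)$;
\item $u_\eps((x',t)+\eps y)$ is $\delta$-close in $C^1(\{|y|\le5R\})$ to $U(\sqrt{a_0}\,y_n)$ or to $U(-\sqrt{a_0}\,y_n)$.
\end{itemize}
Since $U_1'>0$, distinct layers above $x'$ are disjoint. The integral of $e_\eps(x',\cdot)$ over each layer is $\sigma\sqrt{a_0}+O(1/R)$.

Consider a point $x$ with $|x_n|\le\frac18$ and $\dist(x,K_\eps)\le R\eps$, which is $L$-flat for some $L$ large in terms of $R$ and $\delta$. In \eqref{flat} we must have $|b|\le\sqrt{a_\eps(x)}\,R+C$, and therefore $\nu=\pm\nu_\eps(x)+O_R(1/L)$. If in addition $\nu_\eps(x)$ is close enough to $\pm\mathbf n$, in terms of $R$ and $\delta$, then $x$ lies in a layer.

Let $N_\eps(x')$ be the number of layers above $x'$, and let $s_\eps(x')$ be the contribution to $\vartheta_\eps(x')$ of the points outside them. The energy in $\{|x_n|\ge\frac18\}$ tends to zero. Together with \eqref{tail}, \eqref{nbflat} and \eqref{blow}, the previous paragraph gives
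\[
\int_{\{|x'|<1\}}s_\eps\,dx'\le CR^{-2}+o(1).
\]
By Step 3 and Chebyshev's inequality, for large $R$ and small $\eps$ we can choose $x'$ such that $|\vartheta_\eps(x')-\vartheta_0|\le1/R$ and $s_\eps(x')\le1/R$. Then
\begin{equation}\label{count}
\vartheta_0=N_\eps(x')\big(\sigma\sqrt{a_0}+O(1/R)\big)+O(1/R).
\end{equation}
In particular $N_\eps(x')$ is bounded. Letting $R\to\infty$, we find that $\theta(x_0):=\vartheta_0/(\sigma\sqrt{a_0})$ is an integer, equal to $N_\eps(x')$ for large $R$.

\emph{Step 5: parity.} In Step 4 we may also require that $u_\eps(x',t_\pm)$ is within $\delta_0$ of $\chi_{A_0}(x',t_\pm)\one$, for some $t_\pm$ with $\pm t_\pm\in(\frac38,\frac12)$. Each layer joins the $\delta_0$-neighbourhood of one well to that of the other. By \eqref{MM}, the variation of $\Upsilon(u_\eps(x',\cdot))$ on the rest of $[t_-,t_+]$ is at most $C/R$, so no further transition occurs. Hence $N_\eps(x')$ is odd if and only if $A_0$ is a half-space.
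\end{proof}

\section{Stationary states and imaginary time evolution}\label{sec:bec}

We shall use the following Keller--Osserman bound. Let $y\ge0$ satisfy $\partial_ty-\Delta y+\eps^{-2}(y^2-s^2)y\le0$ in $B_r(x_0)\times(0,\infty)$, for some constant $s\ge0$. Then
\begin{equation}\label{KO}
y\le s+C\eps\Big(\frac r{r^2-|x-x_0|^2}+\frac1{\sqrt t}\Big),
\end{equation}
because for $C=C(n)$ large the right-hand side is a supersolution, which is infinite on the parabolic boundary.

\subsection{Stationary states}

\begin{proof}[Proof of Theorem \ref{thmstat}]
We write $u=u_\eps$. All local estimates are on compact subsets of $\D$.

\emph{Step 1: first bounds.} The energy bound gives $\||u|^2-\rho\|_{L^2}\le C\sqrt\eps$. Since $|u|^2$ and $\rho$ have the same integral, $|u|^2\to\rho$ in $L^1(\R^n)$. We can thus fix $\phi\in C_c^\infty(\D)$ with $\int\phi^2u_j^2\ge\alpha_j/2$ for $j=1,2$ and small $\eps$. Testing \eqref{stat} with $\phi^2u_j$, we get
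\[
(\lambda_j-\lambda^2)\int\phi^2u_j^2=\eps^2\int\nabla u_j\cdot\nabla(\phi^2u_j)+\int\phi^2u_j^2\big(|u|^2-\rho+\beta u_{3-j}^2\big)=O(\sqrt\eps).
\]
So $\rho_j:=\lambda_j-V$ equals $\rho+O(\sqrt\eps)$ in $\D$. By \eqref{KO} on small balls, $u_j\le\sqrt\rho+o(1)$ locally uniformly. Elliptic estimates then give $\eps|\nabla u|\le C$ locally.

Let $w:=u/\sqrt{\rho_2}$ and $a_\eps:=\rho_2$. The energy $e_\eps$ of $w$ is locally bounded in $L^1$, and $\dist(w,[0,1]^2)\to0$ locally uniformly. By \eqref{BV}, along a subsequence $w\to(\chi_A,\chi_{\D\setminus A})$ in $L^1_\loc(\D)$. Together with $|u|^2\to\rho$ in $L^1(\R^n)$, this proves the convergence of $u$ stated in (i). It also shows that $\int_A\rho=\alpha_1\in(0,1)$.

\emph{Step 2: the multipliers.} Let $\kappa_\eps:=(\lambda_1-\lambda_2)/(2\eps)$. By \eqref{stat} and \eqref{change}, $F=(2\kappa_\eps\rho_2w_1,0)+\eps qw$. The right-hand side of \eqref{inner} is therefore
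\begin{equation}\label{rhs}
\kappa_\eps\int w_1^2\dv(\rho_2X)\,dx+O(\eps),
\end{equation}
while the left-hand side is bounded. Since $\D$ is connected and $\chi_A$ is not constant in $\D$, there is $X\in C^\infty_c(\D;\R^n)$ with $\int_A\dv(\rho X)\ne0$. Hence $\kappa_\eps$ is bounded, and we may assume that $\kappa_\eps\to\kappa$.

\emph{Step 3: conclusion.} The forcing term of $w$ does not vanish at the well $(1,0)$, so we consider instead $\tilde w_j:=u_j/\sqrt{\rho_j}$. It satisfies
\[
-\eps\Delta\tilde w_j+\frac1\eps\big(\rho_j(\tilde w_j^2-1)+(1+\beta)\rho_{3-j}\tilde w_{3-j}^2\big)\tilde w_j=O(\eps|\nabla\tilde w|+\eps).
\]
Replacing $\rho_1$ by $\rho_2$ changes the left-hand side by $2\kappa_\eps(\tilde w_1^2-1)\tilde w_1$ if $j=1$, and by $2\kappa_\eps(1+\beta)\tilde w_1^2\tilde w_2$ if $j=2$, up to the sign. Both expressions vanish at the two wells. With $a_\eps=\rho_2$, the forcing term of $\tilde w$ thus satisfies
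\[
|f_\eps|\le C\big(\sqrt{W_\beta(\tilde w)}+\eps|\nabla\tilde w|+\eps\big).
\]
Since $\rho_1/\rho_2=1+O(\eps)$ in $C^1_\loc$, the quantities $e_\eps$ and $T_\eps$ associated with $w$ and with $\tilde w$ differ by $o(1)$ in $L^1_\loc$. So $\tilde w$ satisfies Hypothesis \ref{hypu} in $\D$, and the conclusion of Theorem \ref{thmgen} holds for both $\tilde w$ and $w$.

As $\eps|\nabla u|^2-\eps\rho_2|\nabla w|^2\to0$ in $L^1_\loc$, we obtain (ii). Passing to the limit in \eqref{inner} and \eqref{rhs} gives (iii).
\end{proof}

\subsection{Imaginary time evolution}

Given Theorem \ref{thmgen}, the passage to the limit follows Ilmanen \cite{Ilm}.

\begin{proof}[Proof of Theorem \ref{thmflow}]
Let $w:=u_\eps/\sqrt\rho$ and $a_\eps:=\rho$ in $\D$. For every $t$, the difference $g_\eps(u_\eps)-\rho e_\eps$ tends to zero in $L^1_\loc(\D)$. By \eqref{flow} and \eqref{change},
\[
F=-\eps\rho\,\partial_tw+\eps qw,\qquad f_\eps=F/\rho+\eps(\nabla\log\rho\cdot\nabla)w .
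\]
By \eqref{KO}, $\dist(w,[0,1]^2)\to0$ locally uniformly in $\D\times(0,\infty)$. Interior parabolic estimates then give $\eps|f_\eps|\le C$ locally in this set.

Let $D_\eps(t):=\int_{\R^n}\eps|\partial_tu_\eps|^2dx$, which is bounded in $L^1(0,\infty)$ by \eqref{diss}. For $\phi$ as in the statement,
\begin{equation}\label{evol}
\frac d{dt}\int\phi\rho e_\eps\,dx=-I_\eps(t)+\eps\int\phi\,qw\cdot\partial_tw\,dx,
\end{equation}
where
\[
I_\eps(t):=\int\rho\big(\eps\phi|\partial_tw|^2+\eps\,\partial_tw\cdot(\nabla\phi\cdot\nabla)w-e_\eps\partial_t\phi\big)\,dx .
\]
The last term in \eqref{evol} is $O(\sqrt\eps)$ in $L^1(0,\infty)$, and $I_\eps$ is bounded in this space. We apply Helly's theorem to a countable dense family of test functions. This gives a subsequence along which $\rho e_\eps(t)\,dx\rightharpoonup m_t$ for every $t\ge0$.

Let $t>0$ be such that $D_\eps(t)$ is bounded along some further subsequence. By Fatou's lemma, almost every $t$ has this property. Along any such subsequence, $w(t)$ satisfies Hypothesis \ref{hypu}. Theorem \ref{thmgen} gives $m_t=\sigma\theta_t\rho^{3/2}\HH\restr\Sigma_t$ with $\theta_t$ integer valued, and $\eps\rho|\nabla w|^2dx\rightharpoonup m_t$. Passing to the limit in \eqref{inner}, we obtain
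\begin{equation}\label{vel}
\int\Big(\dv_{\Sigma_t}X+\frac32X\cdot\nabla\log\rho\Big)dm_t=\lim_{\eps\to0}\int\eps\rho\,\partial_tw\cdot(X\cdot\nabla)w\,dx .
\end{equation}
By the Cauchy--Schwarz inequality, the right-hand side equals $-\int v\cdot X\,dm_t$ for some $v\in L^2(m_t)$. The same inequality shows that, along the subsequence,
\[
\int\phi|v|^2dm_t\le\liminf_{\eps\to0}\int\eps\rho\,\phi|\partial_tw|^2dx .
\]
Replacing $X$ by $\rho^{-3/2}X$ in \eqref{vel}, we see that $(\Sigma_t,\theta_t)$ has generalised mean curvature $H=v+\frac32(\nabla\log\rho)^\perp$. In particular $v$ depends only on $m_t$, and not on the subsequence.

Now fix $\delta>0$. By Young's inequality, $I_\eps+\delta D_\eps\ge\frac\delta2D_\eps-C/\delta$. Hence $D_\eps(t)$ is bounded along any subsequence on which $(I_\eps+\delta D_\eps)(t)$ is bounded above. By the previous paragraph, for almost every $t$,
\[
\liminf_{\eps\to0}(I_\eps+\delta D_\eps)(t)\ge\int\big(\phi|v|^2-\nabla\phi\cdot v-\partial_t\phi\big)\,dm_t .
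\]
We integrate \eqref{evol} over $(t_1,t_2)$ and use Fatou's lemma. This gives \eqref{brakke} up to an error $C\delta$, and $\delta$ is arbitrary.
\end{proof}

\end{document}
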